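# The convex demixing phase transition holds for every incoherent basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** McCoy and Tropp located the phase transition of convex demixing when the two signals are related by a Haar random orthogonal matrix. For separable polyhedral penalties, we prove that the same transition governs *exact* recovery for *every* orthogonal $d\times d$ matrix whose largest entry $\mu$ is at most $c/\log d$. Only the positions and signs of the signal entries are random. Below the threshold, the failure probability is at most $e^{-c/\mu}$. Both the coherence condition and this probability are optimal up to constants. An explicit Lagrange parameter attains the threshold. We also prove the Donoho–Tanner transition for subsampled Hadamard and cosine transforms and for deterministic incoherent tight frames.

## 1. Introduction

### 1.1 Known results

McCoy and Tropp [1] recover $x_0,y_0\in\mathbb R^d$ from $x_0+Qy_0$, with $Q$ orthogonal, by solving

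$$\text{minimize } f(x)\quad\text{subject to}\quad g(y)\le g(y_0),\quad x+Qy=x_0+Qy_0. \tag{C}$$

Their main theorem assumes that $Q$ is Haar distributed. It says that (C) succeeds with probability at least $1-e^{-\varepsilon d}$ when the upper decay thresholds of the two descent cones sum to less than one. A companion theorem gives failure. They expect similar behavior for the Walsh–Hadamard and cosine transforms. They list as open problems the extension beyond the Haar model and a sharp analysis of the Lagrangian form of (C).

The best subsequent results are of three kinds.

* **Haar matrices.** Amelunxen, Lotz, McCoy and Tropp [2] identified the threshold as a sum of statistical dimensions. The underlying conic intrinsic volumes are now known to be log-concave [4] and to obey central and local limit theorems [3, 5]. The application of these results to recovery requires rotation invariance.
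* **Universality.** Experiments show the Gaussian threshold for $\ell_1$ recovery with partial Fourier and Hadamard matrices [6] and with deterministic frames [7]. Universality is proved for matrices with independent entries [8, 9] and for orthant and hypercube feasibility problems [10]. For randomly signed structured matrices of coherence $d^{-1/2+o(1)}$, Dudeja, Lu and Sen [11, 12] proved universality for finitely many steps of first-order methods and for strongly convex estimators; see also [13, 14]. These last results describe empirical distributions of coordinates and do not give exact recovery.
* **Exact recovery with structured matrices.** For deterministic pairs of bases, Candès and Romberg [15] allow sparsity $\mu^{-2}$ up to logarithmic factors. For randomly subsampled unitary matrices with entries $O(d^{-1/2})$, Chen et al. [16] recently reached a small constant fraction of $d$, on random supports and for all signs. Neither result locates the transition.

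To my knowledge, the sharp threshold for exact $\ell_1$ demixing or recovery was open even for the Walsh–Hadamard matrix.

### 1.2 New results

A *profile* $\nu$ is the law of a random nonempty closed interval $B\subset\mathbb R$ that takes finitely many values and has the same law as $-B$. With $Z$ an independent standard normal variable, put

$$J_\nu(t)=\mathbb E\operatorname{dist}(Z,tB)^2,\qquad \delta(\nu)=\inf_{t>0}J_\nu(t).$$

This is the recipe of [2] for the normalized statistical dimension. Call $\nu$ *conic* if all its intervals are cones. Call it *admissible* if $0<\delta(\nu)<1$, the infimum is attained at some $t_\nu>0$, and either $\nu$ is conic or one of its intervals misses $0$. Set

$$\lambda(\nu)=t_\nu\big/\sqrt{1-\delta(\nu)}.$$

A random pair $(f,x_0)$ *has profile $\nu$* if $f$ is a polyhedral convex function, possibly taking the value $+\infty$, and $\partial f(x_0)$ is a product of independent intervals with law $\nu$. The main examples are admissible for $0<\tau<1$.

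1. **Sparse vectors.** Here $f=\|\cdot\|_1$. The signs of $x_0$ are independent and equal $+1,-1,0$ with probabilities $\tau/2,\tau/2,1-\tau$. The magnitudes are arbitrary. Then $\delta$ is the Donoho–Tanner curve
$$\delta_{\ell_1}(\tau)=\min_{t>0}\big[\tau(1+t^2)+(1-\tau)\mathbb E(|Z|-t)_+^2\big].$$
2. **Sign vectors.** Here $f$ is the convex indicator of $[-1,1]^d$ and $x_0$ is uniform on $\{\pm1\}^d$. Then $\delta=1/2$.
3. **Erasures.** Here $f$ is the convex indicator of a coordinate subspace that contains $x_0$ and includes each coordinate independently with probability $\tau$. Then $\delta=\tau$.

**Theorem 1.** Let $\nu_1,\nu_2$ be admissible, and write $\delta_s=\delta(\nu_s)$ and $\lambda_s=\lambda(\nu_s)$. There is $c=c(\nu_1,\nu_2)>0$ with the following property. Let $(f,x_0)$ and $(g,y_0)$ be independent, with profiles $\nu_1$ and $\nu_2$. Let $Q$ be any fixed orthogonal $d\times d$ matrix, $d\ge2$, and put $\mu=\max_{i,j}|Q_{ij}|$.

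**(a)** Suppose $\delta_1+\delta_2<1$ and $\mu\le c/\log d$. With probability at least $1-e^{-c/\mu}$, every $(x,y)$ with $x+Qy=x_0+Qy_0$ satisfies

$$\lambda_1f(x)+\lambda_2g(y)\ \ge\ \lambda_1f(x_0)+\lambda_2g(y_0)+c\big(\|x-x_0\|_1+\|y-y_0\|_1\big).$$

In particular, $(x_0,y_0)$ is the unique solution of (C), and of the Lagrangian program with weights $\lambda_1,\lambda_2$.

**(b)** Suppose $\delta_1+\delta_2>1$, the intervals of $\nu_1$ are bounded, and $\mu\le c$. With probability at least $1-e^{-cd}$, some feasible point of (C) has $f(x)<f(x_0)$. Then (C) fails, and so does the Lagrangian program for all positive weights.

For example, take a Hadamard or cosine transform. Two sparse vectors are separated exactly if $\delta_{\ell_1}(\tau_1)+\delta_{\ell_1}(\tau_2)<1$, and not if the sum exceeds one. For $\tau_1=\tau_2$ the threshold is about $0.193$, and the same number is the threshold of the channel code in [1]. Combining Examples 1 and 3 gives the Donoho–Tanner transition for basis pursuit with randomly sampled rows.

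**Fixed signals.** As in [1], one can fix the signals and put the randomness in the matrix. Suppose each subdifferential is a fixed product of intervals from $\nu_s$, in which each class $\{I,-I\}$ occurs $d\,\nu_s(\{I,-I\})+O(1)$ times. Use the matrix $S_1QS_2$, where $S_1,S_2$ are independent uniform signed permutations. After a change of coordinates, this is the model of Theorem 1 conditioned on the counts. By Stirling's formula, the conditioning event has probability at least $d^{-C}$. So when $\mu\log d\to0$, both conclusions hold for large $d$ with $c$ halved.

**Theorem 2.** Let $\nu$ be admissible and $\alpha\in(0,1)$. There is $c=c(\nu,\alpha)>0$ with the following property. Let $(f,x_0)$ have profile $\nu$ on $\mathbb R^n$, $n\ge2$. Let $A$ be a fixed matrix and $P$ the orthogonal projector onto its row space. Assume $\max_i|P_{ii}-\alpha|\le c$, and put $\mu=\max_{i\ne j}|P_{ij}|$.

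**(a)** If $\delta(\nu)<\alpha$ and $\mu\le c/\log n$, then with probability at least $1-e^{-c/\mu}$, the point $x_0$ is the unique minimizer of $f$ on $\{Ax=Ax_0\}$.

**(b)** If $\delta(\nu)>\alpha$, the intervals of $\nu$ are bounded, and $\mu\le c$, then with probability at least $1-e^{-cn}$, the point $x_0$ is not a minimizer.

This covers all real unit-norm tight frames with aspect ratio tending to $\alpha$ and coherence $o(1/\log n)$.

**Proposition 3 (optimality).** Let both signals be sparse, with any $\tau_1,\tau_2\in(0,1)$, and put $C_0=\log(4/(\tau_1\tau_2))$. For the Walsh–Hadamard matrix with $d=4^k$, program (C) fails with probability at least $e^{-C_0/\mu}$. There are also orthogonal matrices with $\mu\le4C_0/\log d$ for which it fails with probability tending to one.

Thus, below the threshold, the failure probability for the Walsh–Hadamard matrix is $e^{-\Theta(\sqrt d)}$.

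**Scope.** The theorems use random signs and product subdifferentials. They do not cover the Schatten-norm examples of [1], and the constants are not explicit.

**Method.** We build an approximate dual certificate by message passing, as in [8], using the divergence-free iteration of [17, 18, 11]. Section 3 proves a state evolution for each individual coordinate, assuming only that the matrix entries tend to zero. Section 4 makes the error of the certificate small in $\ell_\infty$, by an iterated truncation modeled on [19]. Section 5 converts this into exact recovery by resampling a few coordinates.

## 2. A common setting

Each coordinate $i\le n$ has a *type* $s(i)$, and $s\mapsto\bar s$ is an involution on types.

**Setting I (Theorem 1).** Here $n=2d$. The first $d$ coordinates have type 1, the others have type 2, and $\bar s=3-s$. Put

$$M=\begin{pmatrix}0&Q\\Q^{\mathsf T}&0\end{pmatrix},\qquad P=\tfrac12(I+M),\qquad\kappa=0.$$

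Fix $a_1,a_2>0$ with $a_1^2+a_2^2=1$, to be chosen later.

**Setting II (Theorem 2).** There is one type. Put

$$M=\frac{P-\alpha I}{\sqrt{\alpha(1-\alpha)}},\qquad \kappa=\frac{1-2\alpha}{\sqrt{\alpha(1-\alpha)}},\qquad a_1=\sqrt{1-\alpha}.$$

In both settings let $V=\operatorname{range}P$. Then $V^\perp$ is the space of perturbations that preserve the observation. Put $b_s=\sqrt{1-a_s^2}$.

A diagonal matrix $\Lambda$ is *constant* if it is deterministic and its entries depend only on the type. Write $\bar\Lambda$ for $\Lambda$ with the types exchanged. Regarding $a$ and $b$ as constant diagonal matrices, we have

$$M=M^{\mathsf T},\qquad M\Lambda M=\bar\Lambda(I+\kappa M),\qquad \operatorname{range}(aM+b)\subset V. \tag{1}$$

Indeed, $aM+b$ equals $2Pb$ in Setting I and $P/\sqrt\alpha$ in Setting II. Each setting is preserved on replacing $V$ by $V^\perp$: use $-Q$, or $(I-P,1-\alpha)$.

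**Reduction to sequences.** From now on we consider a sequence of matrices with $\max_{i,j}|M_{ij}|\to0$. This forces $n\to\infty$. For parts (a) we also assume $\mu\log n\to0$. It suffices to prove the conclusions eventually along every such sequence, with a constant that does not depend on the sequence. Indeed, counterexamples to a theorem for $c=1,\frac12,\frac13,\dots$ would form such a sequence.

We may assume that $|P_{ij}|\le\mu$ for $i\ne j$, and that $P_{ii}\ge1-\beta$ for a fixed $\beta\in(0,1)$. Constants $C$ never depend on $n$.

We use two standard facts about Lipschitz functions $F,G$ of a standard Gaussian vector $\xi$ (see [20] and [21], respectively):

$$\|F-\mathbb EF\|_{L^q}\le C\sqrt q\,\big\||\nabla F|\big\|_{L^q}\qquad(q\ge2), \tag{2}$$

$$\operatorname{Cov}(F,G)=\int_0^1\mathbb E\langle\nabla F(\xi^t),\nabla G(\xi)\rangle\,dt. \tag{3}$$

Here $\xi^t=t\xi+\sqrt{1-t^2}\,\xi'$, and $\xi'$ is an independent copy of $\xi$.

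## 3. State evolution for each coordinate

Let $\xi_1,\dots,\xi_n$ be independent standard Gaussian vectors of a fixed dimension. Consider finitely many vectors in $\mathbb R^n$ defined by

$$z^k=Mu^k,\qquad u^k_i=\varphi_k(\xi_i,z^1_i,\dots,z^{k-1}_i),\qquad k=1,\dots,K.$$

The functions $\varphi_k$ may depend on the type of $i$, but not on $n$. They are smooth and jointly odd, and their derivatives of each positive order are bounded.

The *Gaussian model* of type $s$, with expectation $\mathbb E_s$, is a vector $(\xi_*,Z^1,\dots,Z^K)$. Here $\xi_*$ is standard Gaussian, and $(Z^k)$ is an independent centered Gaussian vector with covariance defined recursively by

$$\mathbb E_s[Z^kZ^l]=\mathbb E_{\bar s}[\varphi_k\varphi_l]. \tag{4}$$

We call $(z^k)$ a *system* if

$$\mathbb E_s[\partial\varphi_k/\partial z^l]=0\qquad\text{for all } s \text{ and } l<k. \tag{5}$$

Write $X_i=(\xi_i,z_i^1,\dots,z_i^K)$. The map $\xi\mapsto X$ is odd and $C$-Lipschitz. By (2), each moment of $X_i$ is bounded uniformly in $i$ and $n$.

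**Theorem 4.** In every system, for every sequence of indices $i=i_n$ of type $s$, the vector $X_i$ converges in law to the Gaussian model of type $s$.

*Proof.* A *local matrix* is $\operatorname{diag}(\psi(X_i))$, where $\psi$ is smooth and bounded with bounded derivatives. The function $\psi$ may depend on the type, but not on $n$. The matrix is *even* or *odd* if $\psi$ is. It is *centered* if it is even and $\mathbb E_s\psi=0$ for each $s$.

A *word* is a product $W=MD_1M\cdots D_mM$, with $m\ge0$ and all $D_j$ centered. It is *thin* if

$$\max_i\mathbb E\max_j|W_{ij}|\to0.$$

Words have deterministically bounded operator norms, so thinness extends to all moments of $\max_j|W_{ij}|$.

Give $\xi$ depth $0$. Give $z^k$ depth one more than the largest depth of a variable on which $\varphi_k$ depends. We prove two statements by induction on $r$.

* $A_r$: the theorem holds for all systems of depth at most $r$.
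* $B_r$: in all such systems, all words are thin.

The statement $A_0$ is trivial. For fixed $t$, the vectors $X(\xi)$ and $X(\xi^t)$ together form a *doubled* system of the same depth, driven by $(\xi,\xi')$. All integrands arising from (3) below are bounded, so by dominated convergence it suffices to estimate them for fixed $t$.

**Step 1: Gram matrices of gradients.** Let $X^p,X^q\in\mathbb R^n$ be two components of $X$ in a system of depth at most $r$. Put $\Gamma^{pq}_{ij}=\langle\nabla X^p_i(\xi^t),\nabla X^q_j(\xi)\rangle$. We claim that

$$\Gamma^{pq}=\Lambda^{pq}+\sum DWD', \tag{6}$$

where the sum is finite, $\Lambda^{pq}$ is constant and independent of $n$, and $D,D'$ are even local matrices of the doubled system. Each $W$ is a word in the variables of depth at most $r-1$ of the doubled system. Moreover, $\Lambda^{pq}=0$ if exactly one of $X^p,X^q$ is a component of $\xi$. For $r=0$ the sum is empty.

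The first derivatives of $\varphi_k$ are even, and those in (5) are centered. By the chain rule, the Jacobian of $z^k$ with respect to a component of $\xi$ is therefore a sum of terms $WD$ with $D$ even. It remains to put a product $WD\tilde W$ in the form (6).

Write $D=D^\circ+\Lambda$, with $D^\circ$ centered and $\Lambda$ constant. Then $WD^\circ\tilde W$ is a word. Writing $W=W_0M$ and $\tilde W=M\tilde W_0$, we get from (1)

$$W\Lambda\tilde W=W_0\bar\Lambda\tilde W_0+\kappa W_0\bar\Lambda M\tilde W_0.$$

The second term has the required form. So does the first if $W_0$ or $\tilde W_0$ is the empty product. Otherwise the first term is again of the form $WD\tilde W$, with shorter words. Induction on length proves (6).

**Step 2: $A_r$ and $B_{r-1}$ imply $B_r$.** For $r=0$, only $A_0$ is needed. We induct on the length of the word $W$; the word $M$ is thin by assumption. If $Y$ is a product of local matrices and copies of $M$, then

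$$\nabla Y_{ij}=\sum_{Y=Y'DY''}\ \sum_l Y'_{il}Y''_{lj}\nabla D_{ll}, \tag{7}$$

where the outer sum runs over the local factors. Also $|\sum_lv_l\nabla D_{ll}|\le C\|v\|_2$ for every $v$.

*Fluctuations.* By (2), (7) and Cauchy–Schwarz,

$$\mathbb E\sum_j(W_{ij}-\mathbb EW_{ij})^4\le C\sum_{W=W'DW''}\mathbb E\sum_j\Big(\sum_l (W'_{il})^2(W''_{lj})^2\Big)^2\le C\sum_{W'}\mathbb E\sum_l(W'_{il})^4.$$

This tends to zero uniformly in $i$, because each $W'$ is a shorter word. Since $\sum_j(\mathbb EW_{ij})^2\le C$, it remains to prove that $\max_{i,j}|\mathbb EW_{ij}|\to0$.

*Means.* Write $W=MD\hat W$. By $A_r$ we have $\max_k|\mathbb ED_{kk}|\to0$. Also $\sum_k|M_{ik}\hat W_{kj}|\le C$. Hence

$$\mathbb EW_{ij}=\sum_kM_{ik}\operatorname{Cov}(D_{kk},\hat W_{kj})+o(1).$$

By (3) and (7), we must bound, for each splitting $\hat W=W'\tilde DW''$, the quantity

$$\mathbb E\sum_{k,l}M_{ik}\Gamma_{kl}W'_{kl}W''_{lj},\qquad \Gamma_{kl}=\langle\nabla D_{kk}(\xi^t),\nabla\tilde D_{ll}(\xi)\rangle.$$

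Derivatives of even functions are odd. So by (6), $\Gamma$ is a bounded diagonal matrix plus a sum of terms $OUO'$, where $O,O'$ are odd local matrices and $U$ is a word covered by $B_{r-1}$. The diagonal part contributes at most $C\,\mathbb E(\sum_kM_{ik}^2(W'_{kk})^2)^{1/2}=o(1)$. A term $OUO'$ contributes

$$\sum_kM_{ik}\,\mathbb E[O_{kk}Y_k],\qquad Y_k=\sum_lU_{kl}W'_{kl}v_l,\qquad v=O'W''e_j.$$

By oddness, $\mathbb EO_{kk}=0$. We may therefore apply (3) again, now to the Gaussian vector $(\xi,\xi')$, and differentiate $Y_k$ by (7). For a local factor $E$, let $S_{km}=\langle\nabla O_{kk},\nabla E_{mm}\rangle$, with the first gradient taken at the interpolated point. Then $\|S\|\le C$. With $\circ$ denoting the entrywise product, $\langle\nabla O_{kk},\nabla Y_k\rangle$ is a sum of terms of three kinds:

$$\begin{aligned}
&\textstyle\sum_l[(U_1\circ S)U_2]_{kl}\,W'_{kl}\,v_l &&\text{for } U=U_1EU_2,\\
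&\textstyle\sum_l[(W_1\circ S)W_2]_{kl}\,U_{kl}\,v_l &&\text{for } W'=W_1EW_2,\\
&\textstyle\sum_l[(U\circ W')Y']_{kl}\,S_{kl}\,(Y''e_j)_l &&\text{for } O'W''=Y'EY''.
\end{aligned}$$

Each has the form $\sum_lR_{kl}T_{kl}w_l$, with $\|T\|\le C$ and $\|w\|_2\le C$. The Euclidean norm $\rho_k$ of row $k$ of $R$ is at most $C$ times the largest absolute entry in row $k$ of $U_1$, $W_1$ or $W'$, respectively. These words are thin. Hence

$$\mathbb E\Big|\sum_{k,l}M_{ik}R_{kl}T_{kl}w_l\Big|\le\mathbb E\Big[\Big(\sum_kM_{ik}^2\rho_k^2\Big)^{1/2}\Big(\sum_{k,l}T_{kl}^2w_l^2\Big)^{1/2}\Big]\le C\max_k(\mathbb E\rho_k^2)^{1/2}\to0,$$

uniformly in $i$ and $j$. This proves $B_r$.

**Step 3: $A_r$ and $B_r$ imply $A_{r+1}$.** Let $\psi(x)=\exp(\sqrt{-1}\langle\theta,x\rangle)$. By (3), (6) and $B_r$,

$$\mathbb E[X_i^p\psi(X_i)]=\sum_q\int_0^1\mathbb E[\Gamma^{pq}_{ii}\,\partial_q\psi(X_i)]\,dt=\sum_q\Sigma^{pq}_{s(i)}\,\mathbb E\,\partial_q\psi(X_i)+o(1),$$

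where $\Sigma_s^{pq}=\int_0^1\Lambda_s^{pq}\,dt$. So the characteristic function $\chi$ of any subsequential limit satisfies $\nabla\chi(\theta)=-\chi(\theta)\Sigma_s\theta$. The limit is therefore centered Gaussian and depends only on $s$. Its $\xi$-part and $z$-part are independent.

To identify the covariance, apply (1) with $\Lambda$ the indicator of type $s$:

$$\sum_{s(i)=s}z_i^kz_i^l=\sum_{s(i)=\bar s}u_i^k\,(u_i^l+\kappa z_i^l).$$

Take expectations, average, and pass to the limit. The law of the arguments of $\varphi_k$ and $\varphi_l$ is known from $A_r$. The $\kappa$-term vanishes by Gaussian integration by parts and (5). This gives (4). ∎

## 4. Approximate certificates

Write $\operatorname{dist}_2$ and $\operatorname{dist}_\infty$ for distances in $\ell_2$ and $\ell_\infty$. The next lemma is the source of the hypothesis $\mu\log n\to0$.

**Lemma 5.** Assume $\mu\log n\to0$. For each $p\ge4$ there is $c_p=c_p(\beta)>0$ with the following property. Let $L,\varepsilon,\gamma>0$ be independent of $n$ and satisfy $L(\varepsilon/\gamma)^{p/2}\le c_p\varepsilon$. Let $y\in\mathbb R^n$ be an odd $L$-Lipschitz function of a standard Gaussian vector, with $\max_i\|y_i\|_{L^p}\le\varepsilon$ for large $n$. Then

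$$\limsup\mathbb E\operatorname{dist}_\infty(y,V)\le4\gamma.$$

*Proof.* Put $\vartheta=(1+\beta)/2$. Let $K$ be the largest integer with $\vartheta^K\ge(\log n)^{-3/4}$, so that $K=O(\log\log n)$. For $0\le k<K$, put

$$\gamma_k=\frac{\gamma}{\min(k+1,K-k)^2},\qquad S_k(x)=\operatorname{sgn}(x)(|x|-\gamma_k)_+.$$

Define $y^0=y$ and $y^{k+1}=(I-P)S_k(y^k)$, with $S_k$ applied coordinatewise. Each $y^k$ is odd and $L$-Lipschitz. Modulo $V$, the vector $y^k-y^{k+1}$ equals $y^k-S_k(y^k)$, whose entries are at most $\gamma_k$ in absolute value. Thus

$$\operatorname{dist}_\infty(y,V)\le4\gamma+\|y^K\|_\infty.$$

Put $m_k(q)=\max_i\|y_i^k\|_{L^q}$. Let $N$ be the off-diagonal part of $I-P$, so that $|N_{ij}|\le\mu$ and $\sum_jN_{ij}^2\le1$. Let $\chi:\mathbb R\to[0,1]$ be $(2/\gamma_k)$-Lipschitz, equal to $0$ for $|x|\le\gamma_k/2$ and to $1$ for $|x|\ge\gamma_k$. Set

$$R_i=\Big(\sum_jN_{ij}^2\chi(y_j^k)^2\Big)^{1/2}.$$

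The variable $(NS_k(y^k))_i$ has mean zero, and its gradient has norm at most $LR_i$. The variable $R_i$ is $(2\mu L/\gamma_k)$-Lipschitz. By Markov's inequality, $\mathbb ER_i\le(2m_k(p)/\gamma_k)^{p/2}$. Two applications of (2) give, for all $q\ge2$,

$$m_{k+1}(q)\le\beta m_k(q)+C\sqrt q\,L\Big(\frac{2m_k(p)}{\gamma_k}\Big)^{p/2}+\frac{CL^2q\mu}{\gamma_k}, \tag{8}$$

with $C$ absolute.

We claim that $m_k(p)\le\varepsilon\vartheta^k$ for all $k\le K$ when $n$ is large. If this holds for some $k<K$, then

$$L\big(2m_k(p)/\gamma_k\big)^{p/2}\le c_p\varepsilon\big(2\vartheta^k(k+1)^2\big)^{p/2}\le c_pC_p\,\varepsilon\vartheta^k, \tag{9}$$

where $C_p$ depends only on $p$ and $\beta$. Take $q=p$ in (8). For small $c_p$, the middle term is at most $\frac12(\vartheta-\beta)\varepsilon\vartheta^k$. The last term is $O(K^2/\log n)=o(\vartheta^K)$. The claim follows by induction.

Now iterate (8) with $q=\log n$. Use (9), the bound $m_0(q)\le CL\sqrt q$, and $1/\gamma_k\le(K-k)^2/\gamma$. This gives

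$$m_K(q)\le C\beta^K\sqrt q+C\sum_{k<K}\beta^{K-1-k}\big(\sqrt q\,\vartheta^k+q\mu(K-k)^2\big)=O\big(\sqrt q\,\vartheta^K+q\mu\big)\to0.$$

Finally, $\mathbb E\|y^K\|_\infty\le e\,m_K(\log n)$. ∎

Let $G(z,\omega)$ be a function on $\mathbb R\times\mathbb R^2$, and write $G'=\partial G/\partial z$. Call $G$ *$a$-good* if, under the standard Gaussian measure,

$$\mathbb EG^2=1,\qquad \mathbb EG'>a\sqrt{\max(1,\mathbb EG'^2)}.$$

**Proposition 6.** For each type $s$, let $G_s$ be odd, smooth with bounded derivatives, and $a_s$-good. Let $\eta>0$. There are independent standard Gaussian vectors $\omega_i\in\mathbb R^2$ and random variables $\zeta_i$ such that, with $u_i=G_{s(i)}(\zeta_i,\omega_i)$:

1. On each type, the empirical law of $(\zeta_i,\omega_i)$ converges weakly in probability to the standard Gaussian law. Each moment of $\zeta_i$ is uniformly bounded.
2. $\limsup n^{-1}\mathbb E\operatorname{dist}_2(u,V)^2\le\eta^2$.
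3. If $\mu\log n\to0$, then $\limsup\mathbb E\operatorname{dist}_\infty(u,V)\le\eta$.

*Proof.* We suppress the type. Put $\rho=a/\mathbb EG'<1$. With a further Gaussian variable $\omega'$, define

$$F(z,\omega,\omega')=G\big(\rho z+\sqrt{1-\rho^2}\,\omega',\omega\big),\qquad\varphi=(F-az)/b.$$

Then $\mathbb EF^2=1$, $\mathbb E[ZF]=\mathbb EF'=a$ and $\mathbb EF'^2<1$. So for some $\theta\in(0,1)$ and all types,

$$\mathbb E\varphi^2=1,\qquad\mathbb E\varphi'=0,\qquad\mathbb E\varphi'^2=\frac{\mathbb EF'^2-a^2}{1-a^2}\le\theta^2.$$

Take $\xi_i=(\omega_i,\omega_i',z_i^0)$ standard Gaussian, and iterate

$$z^{k+1}=M\varphi(z^k,\omega,\omega').$$

By induction, each $Z^k$ in the Gaussian model is standard normal and independent of $(\omega,\omega')$. Hence (5) holds and this is a system.

For jointly Gaussian standard normal variables $Z,\tilde Z$, independent of $(\omega,\omega')$,

$$\mathbb E(\varphi(Z)-\varphi(\tilde Z))^2\le\mathbb E\varphi'^2\cdot\mathbb E(Z-\tilde Z)^2.$$

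This follows from the Hermite expansion in $z$, since $1-r^j\le j(1-r)$ for $|r|\le1$. By (4), we get $\mathbb E_s(Z^{k+1}-Z^k)^2\le2\theta^{2k}$.

For a fixed $T$, put

$$\zeta=\rho z^T+\sqrt{1-\rho^2}\,\omega',\qquad y=a(z^T-z^{T+1}).$$

Then $u=az^T+b\varphi(z^T)$. So $u-y=(aM+b)\varphi(z^T)$ lies in $V$, by (1).

Assertion 1 follows from Theorem 4, because averages of Lipschitz functions of $(\zeta_i,\omega_i)$ have variance $O(1/n)$ by (2). Theorem 4 also gives $\max_i\|y_i\|_{L^p}\le C_p'\theta^T$ for large $n$, where $C_p'$ depends only on $p$. This proves assertion 2 when $T$ is large.

The vector $y$ is odd and $C_1^{T+1}$-Lipschitz in $\xi$, with $C_1$ independent of $T$. Choose $p\ge4$ with $C_1\theta^{p/2-1}<1$. For large $T$, Lemma 5 applies with $L=C_1^{T+1}$, $\varepsilon=C_p'\theta^T$ and $\gamma=\eta/4$. This proves assertion 3. ∎

**Smoothing.** Represent a profile by a step function $B(\omega)$ on $\mathbb R^2$ with $B(-\omega)=-B(\omega)$ almost everywhere. The absolute value of the first coordinate selects a class $\{I,-I\}$, and the sign of the second selects a member.

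Suppose $G(z,\omega)$ is odd and $a$-good, depends on $\omega$ only through $B(\omega)$, and is continuous and piecewise linear in $z$. Truncate its values to $[-k,k]$. Convolve with an even smooth probability density supported in the ball of radius $1/k$. Then divide by the $L^2$ norm. The result $G^{(k)}$ is odd and smooth with bounded derivatives. By dominated convergence, $G^{(k)}\to G$ and $(G^{(k)})'\to G'$ in $L^2$. So $G^{(k)}$ is $a$-good for large $k$.

## 5. Exact recovery

Let $\Pi_B$ denote the projection onto $B$, and let $\sigma_B(h)=\sup_{u\in B}\langle u,h\rangle$. Call a profile *$a$-good* if $G=\Pi_B(vz)$ is $a$-good for some $v>0$. In that case $B$ has positive length with positive probability.

This property is stable in the following sense:

> **(S)** Let $B$ have an $a$-good profile. Suppose either that $B^j=B\cap[-j,j]$, or that $B$ and the $B^j$ have uniformly bounded profiles and the endpoints of $B^j$ converge in probability to those of $B$. Then $B^j$ is $a$-good for large $j$.

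Indeed, $\mathbb EG^2$, $\mathbb EG'$ and $\mathbb EG'^2$ are continuous in $v>0$, and they converge locally uniformly as $j\to\infty$. The function $v\mapsto\mathbb E\Pi_B(vZ)^2$ is strictly increasing. So the normalization $\mathbb EG^2=1$ holds for $B^j$ at some $v_j\to v$, and the strict inequality persists.

Put $H=\{h\in V^\perp:\|h\|_1\le1\}$. For a compact box $\mathbf B=\prod_iB_i$, define

$$\Delta(\mathbf B)=\max_{h\in H}\,(-\sigma_{\mathbf B}(h))\ge0.$$

**Lemma 7.** Assume $\mu\log n\to0$. Let the $B_i$ be independent, with a bounded $a_s$-good profile on each type $s$. Then $\mathbb E\Delta(\mathbf B)\to0$.

*Proof.* Apply Proposition 6 to the smoothings $G^{(k)}$ of $\Pi_{B(\omega)}(vz)$, and put $B_i=B(\omega_i)$.

For every $z$, the value $G^{(k)}(z,\omega)$ lies between the correspondingly smoothed and normalized endpoints of $B(\omega)$. These bounds do not depend on $z$, and they converge in $L^1$ to the true endpoints. The $\omega_i$ are independent and $B$ takes finitely many values. It follows that

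$$\bar u:=\mathbb E[u\mid\mathbf B]\in\mathbf B+[-\eta_k,\eta_k]^n,$$

where $\eta_k\to0$ does not depend on $n$. For $h\in H$,

$$-\sigma_{\mathbf B}(h)\le\eta_k-\langle\bar u,h\rangle\le\eta_k+\operatorname{dist}_\infty(\bar u,V).$$

Jensen's inequality gives $\limsup\mathbb E\Delta(\mathbf B)\le\eta_k+\eta$. Both terms can be made arbitrarily small. ∎

**Proposition 8.** Assume $\mu\log n\to0$. Let the $B_i$ be independent, with an $a_s$-good profile on each type $s$. There is $c>0$, independent of the sequence of matrices, such that for large $n$,

$$\mathbb P\big\{\sigma_{\mathbf B}(h)\ge c\|h\|_1\text{ for all }h\in V^\perp\big\}\ge1-e^{-c/\mu}.$$

*Proof.* By (S), we may shrink the intervals so that all lie in some $[-R,R]$. By symmetry, $\mathbb E\sigma_{B_i}(x)$ equals $|x|$ times the mean half-length of $B_i$. So $\mathbb E\sigma_{B_i}(x)\ge\ell|x|$ for some $\ell>0$. For a small $p>0$, to be chosen below, put

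$$\Phi=\max_{h\in H}\big[p\ell\|h\|_1-\sigma_{\mathbf B}(h)\big].$$

*Resampling.* Let $\mathbf B',\mathbf B''$ be independent copies of $\mathbf B$, and let the $\theta_i$ be independent Bernoulli$(p)$ variables. Realize $B_i$ as $B_i''$ if $\theta_i=1$, and as $B_i'$ otherwise. Put $Y_i=\theta_i(\sigma_{B_i''}-\sigma_{B_i'})$.

Given $\mathbf B'$, the random functions $Y_i$ are independent and $2R\theta_i$-Lipschitz. Their conditional means satisfy $\bar Y_i(x)\ge p\ell|x|-p\sigma_{B_i'}(x)$. Therefore

$$p\ell\|h\|_1-\sigma_{\mathbf B}(h)\le-(1-p)\sigma_{\mathbf B'}(h)-\sum_i(Y_i-\bar Y_i)(h_i).$$

Introduce conditionally independent copies $(\tilde Y_i,\tilde\theta_i)$ and independent uniform signs $\epsilon_i$. Symmetrization and contraction [22] give

$$\mathbb E\Phi\le\mathbb E\max_{h\in H}\Big[-(1-p)\sigma_{\mathbf B'}(h)-\sum_i\epsilon_i(Y_i-\tilde Y_i)(h_i)\Big]\le\mathbb E\Delta(\mathbf B^*),$$

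where

$$B_i^*=(1-p)B_i'+2R\epsilon_i(\theta_i+\tilde\theta_i).$$

The contraction step is applied one coordinate at a time, in the following form. For continuous $F$ and $L$-Lipschitz $\psi$,

$$\mathbb E_\epsilon\max_h[F(h)+\epsilon\psi(h_i)]\le\tfrac12\max_{h,h'}\big[F(h)+F(h')+L|h_i-h_i'|\big]=\mathbb E_\epsilon\max_h[F(h)+\epsilon Lh_i].$$

The intervals $B_i^*$ are independent, symmetric, finitely valued and uniformly bounded. They converge in probability to $B_i'$ as $p\to0$. By (S), we can fix $p>0$, depending only on the profiles and the $a_s$, so that their profiles are $a_s$-good. Lemma 7 now gives $\mathbb E\Phi\to0$.

*Concentration.* We use [23, Theorem 6.7]. Let $\Phi$ be a function of independent variables, and let $\Phi_i$ be its infimum over the $i$th variable. If $\sum_i(\Phi-\Phi_i)^2\le w$ always holds, then $\mathbb P\{\Phi>\mathbb E\Phi+x\}\le e^{-x^2/(2w)}$.

Let $h$ attain the maximum defining $\Phi$. Then $\Phi-\Phi_i\le2R|h_i|$. Since $Ph=0$, we have $(1-\beta)|h_i|\le\mu\|h\|_1$ for every $i$. Hence $\|h\|_2^2\le\mu/(1-\beta)$, and we may take $w=4R^2\mu/(1-\beta)$.

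For large $n$ we have $\mathbb E\Phi\le p\ell/4$, so $\mathbb P\{\Phi>p\ell/2\}\le e^{-c/\mu}$. When $\Phi\le p\ell/2$, homogeneity gives $\sigma_{\mathbf B}(h)\ge\frac12p\ell\|h\|_1$ on $V^\perp$. ∎

**Proof of Theorems 1(a) and 2(a).** For an admissible profile, put $\pi_t=\Pi_{tB}(Z)$ and $r_t=Z-\pi_t$. The function $J_\nu$ is convex and continuously differentiable, with

$$J_\nu'(t)=-2\,\mathbb E\sigma_B(r_t)=-\tfrac2t\,\mathbb E[\pi_tr_t]. \tag{10}$$

At a minimizer, $\mathbb E[\pi_tr_t]=0$. The derivatives $\pi_t'$ and $r_t'$ with respect to $Z$ take only the values $0$ and $1$. Gaussian integration by parts therefore gives, at a minimizer,

$$\mathbb E\pi_t^2=\mathbb E\pi_t'=\mathbb E\pi_t'^2=1-\delta,\qquad\mathbb Er_t^2=\mathbb Er_t'=\mathbb Er_t'^2=\delta. \tag{11}$$

Consider

$$G=\Pi_{\lambda(\nu)B}\big(Z/\sqrt{1-\delta}\big)=\pi_{t_\nu}/\sqrt{1-\delta}.$$

It satisfies $\mathbb EG^2=\mathbb EG'^2=1$ and $\mathbb EG'=\sqrt{1-\delta}$. Hence $\lambda(\nu)B$ is $a$-good whenever $a^2<1-\delta$.

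In Setting I, the hypothesis $\delta_1+\delta_2<1$ lets us choose $a_s^2<1-\delta_s$ with $a_1^2+a_2^2=1$. In Setting II, the hypothesis says that $a_1^2=1-\alpha<1-\delta$. Apply Proposition 8 to $\lambda_1\partial f(x_0)\times\lambda_2\partial g(y_0)$, or to $\lambda(\nu)\partial f(x_0)$. The subgradient inequality $f(x_0+h)\ge f(x_0)+\sigma_{\partial f(x_0)}(h)$, and its analogue for $g$, finish the proof. ∎

## 6. Failure

**Proof of Theorems 1(b) and 2(b).** We apply Section 4 with $V^\perp$ in place of $V$. In Setting I, choose $a_s^2<\delta_s$. In Setting II, the parameter for $V^\perp$ satisfies $a_1^2=\alpha<\delta$.

For each type, take $G=r_t/\|r_t\|_{L^2}$, with $t$ chosen as follows.

* If the profile is conic, take $t=1$. Then $\sigma_B(G)=0$ identically.
* Otherwise $J_\nu(t)\to\infty$ as $t\to\infty$. Take $t$ slightly larger than the largest minimizer. Then $\mathbb E\sigma_B(G)<0$, by (10).

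In both cases $G$ is $a_s$-good, by (11) and continuity. The profile of type 1 is bounded and admissible, so it is not conic.

Fix $\eta\in(0,1)$. Apply Proposition 6 to smoothings at $L^2$ distance less than $\eta$ from $G$. Put $B_i=B(\omega_i)$ and $h_i=G(\zeta_i,\omega_i)$, using the unsmoothed $G$. By assertion 1, averages of almost everywhere continuous functions of polynomial growth converge in probability. Combine this with assertion 2 and Markov's inequality. For large $n$, with probability at least $1/2$, the box $\mathbf B$ then admits a vector $h$ such that

$$\operatorname{dist}_2(h,V^\perp)\le3\eta\sqrt n,\qquad\|h\|_4^4\le Cn,$$

$$\sum_{s(i)=s}\sigma_{B_i}(h_i)\le-c_1n\ \text{ for each nonconic type } s,\qquad\sigma_{B_i}(h_i)=0\ \text{ on conic types.}$$

The constants $C$ and $c_1>0$ do not depend on $\eta$. Let $\mathcal E$ be the set of boxes that admit such a vector.

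By the bounded differences inequality, with probability at least $1-2e^{-\eta^8n/2}$, the box $\mathbf B$ agrees with some box in $\mathcal E$ outside a set $S$ of at most $\eta^4n$ coordinates. Take the vector $h$ for that box and set its entries in $S$ to zero. This moves $h$ by at most $|S|^{1/4}\|h\|_4\le C\eta\sqrt n$. The resulting sums, computed for $\mathbf B$, differ from the old ones by at most $C\eta n$, because only finite endpoints contribute. On conic types they remain zero.

Finally, move $h$ into $V^\perp$ by changing only coordinates of type 1. In Setting I, replace the first block $h^{(1)}$ by $-Qh^{(2)}$. In Setting II, project. This moves $h$ by at most $C\eta\sqrt n$. The intervals of type 1 are bounded, so their sum changes by at most $C\eta n$.

For a small fixed $\eta$, we obtain $h\in V^\perp$ with $\sigma_{\partial f(x_0)}(h^{(1)})<0$ and, in Setting I, $\sigma_{\partial g(y_0)}(h^{(2)})\le0$. For a polyhedral convex function,

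$$f(x_0+\epsilon h)=f(x_0)+\epsilon\,\sigma_{\partial f(x_0)}(h)$$

for all small $\epsilon>0$. So a short step along $h$ is feasible and strictly decreases $f$. ∎

## 7. Optimality

**Proof of Proposition 3.** Let $m\le d$ be powers of $4$. Let $Q$ be block diagonal, with $d/m$ normalized Walsh–Hadamard blocks of size $m$. Then $\mu=m^{-1/2}$.

Index a block by $\mathbb F_2^{\log_2m}$, and let $S$ be a subspace of half the dimension. Then $|S|=|S^\perp|=1/\mu$ and $Q\mathbf 1_S=\mathbf 1_{S^\perp}$. With probability $(\tau_1\tau_2/4)^{1/\mu}=e^{-C_0/\mu}$, we have $y_0>0$ on $S$ and $x_0<0$ on $S^\perp$. On this event, a short step along $(\mathbf 1_{S^\perp},-\mathbf 1_S)$ preserves the observation and decreases both $\ell_1$ norms.

The blocks are independent, so

$$\mathbb P\{\text{(C) succeeds}\}\le\big(1-e^{-C_0/\mu}\big)^{d\mu^2}.$$

Taking $m=d$ proves the first claim. For the second, choose $m$ with

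$$\frac{\log d}{4C_0}\le\sqrt m\le\frac{\log d}{2C_0}.$$

The success probability is then at most $\exp(-\mu^2\sqrt d)$, which tends to zero. ∎
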